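\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{xcolor}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\oH}{\overline{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
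\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Dfn}[1]{\emph{\color{blue}#1}}

\title[On the growth of tensor invariants]{On the growth of the tensor invariants \\ of an arbitrary group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the asymptotic behaviour of the dimension of the space of
invariant tensors in $V^{\otimes n}$, for every finite-dimensional complex
representation $V$ of every group. No reductivity is assumed. The dimension is
asymptotic to $C(n)\,\beta^n n^{-\delta/2}$, where $C(n)$ is periodic, $\beta$
is an algebraic number and $\delta$ is the dimension of an algebraic group.
Both $\beta$ and $\delta$ are read off from a Harder--Narasimhan filtration
of~$V$. As a consequence we find all the cases in which the generating function
is rational. For reductive groups these sequences are P-recursive. We show that
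this fails in general, using a solvable group constructed from ten points on a
cubic curve.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We consider the sequences
\[ a_V(n)=\dim\,(V^{\otimes n})^G, \]
where $G$ is a group and $V$ is a finite-dimensional complex representation
of~$G$. If $G$ is reductive then $a_V(n)$ is the integral of the $n$-th power of
the character over a maximal compact subgroup. The sequence is then
P-recursive, see \cite{SS}, and its asymptotic behaviour can be found by the
saddle point method, see \cite{Biane,TZ,CEO}. Bostan, Tirrell, Westbury and
Zhang \cite{BTWZ} worked out two families in detail, for $G_2$ and for $\SL(3)$.
In particular they show that the seven-dimensional representation of $G_2$
gives $a_V(n)\sim C\,7^n n^{-7}$.

Groups which are not reductive also give familiar sequences. Some are listed in
Figure~\ref{fig:seq}. The unitriangular group $U_3$ gives the Motzkin numbers.
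The stabiliser $G_2'\subset G_2$ of a highest weight vector in $\bC^7$ counts the
axis walks of \cite{BTWZ}, and so gives the Baxter numbers. The last row is for
the Borel subgroup $B$ of $\SL(2)$ and is explained in Example~\ref{ex:B}.

\begin{figure}[h]
\begin{tabular}{cc|rrrrrrr|cc}
$G$ & $V$ & 0 & 1 & 2 & 3 & 4 & 5 & 6 & $\beta$ & $\delta$\\ \hline
$G_2$ & $\bC^7$ & 1&0&1&1&4&10&35 & $7$ & $14$\\
$U_3$ & $\bC^3$ & 1&1&2&4&9&21&51 & $3$ & $3$\\
$G_2'$ & $\bC^7\oplus\bC$ & 1&2&6&22&92&422&2074 & $8$ & $8$\\
$B$ & $\bC^6$ & 1&1&5&13&73&241&1401 & $4\sqrt2$ & $4$
\end{tabular}
\caption{Four sequences with $a_V(n)$ of order $\beta^nn^{-\delta/2}$.}
\label{fig:seq}
\end{figure}

For a general group the character of $V$ does not determine the sequence, and
the relevant rings of invariants need not be finitely generated \cite{Nagata}.
The cases which have been understood are those which reduce to a reductive
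group. Almkvist, Dicks and Formanek \cite{AFD} proved that a single unipotent
matrix gives an algebraic generating function. A maximal unipotent subgroup of
a reductive group counts the irreducible summands of $V^{\otimes n}$, and this
case is covered by \cite{Biane,CEO}. For arbitrary groups there are recent
results on the number of indecomposable summands \cite{COT,CEO} and on the
number of trivial summands \cite{Sheu}. However, an invariant tensor need not
span a direct summand. As far as we know, no formula for the growth rate of
$a_V(n)$ was available in general.

Our main result, proved in \S\ref{sec:asy}, holds for every group.

\begin{thm}\label{thm:main}
Let $V$ be a finite-dimensional complex representation of a group~$G$, and
assume that $a_V(n)\ne0$ for some $n\geqslant1$. There are an algebraic number
$\beta>0$, an integer $\delta\geqslant0$ and a periodic sequence
$C(n)\geqslant0$ such that $a_V(n)=0$ whenever $C(n)=0$, and
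\[ a_V(n)\sim C(n)\,\beta^n\,n^{-\delta/2} \]
as $n\to\infty$ through the other integers.
\end{thm}

The numbers $\beta$ and $\delta$ are explicit. Without changing the sequence, we
may replace $V$ by the smallest subspace whose tensor powers contain all the
invariant tensors, and $G$ by the Zariski closure of its image. We then call the
pair $(G,V)$ \emph{reduced}. Each homomorphism $\theta$ from the character group
of $G$ to $\bR$ assigns the slope $\theta(\det M)/\dim M$ to a $G$-module $M$.
This gives a Harder--Narasimhan filtration of $V$, with quotients
$W_1,\dots,W_k$ of slopes $s_1>\dots>s_k$. These notions are recalled in
\S\ref{sec:inv}.

\begin{thm}\label{thm:formula}
Let $(G,V)$ be reduced. Then
\[ \beta=\min_\theta\ \sum_{i=1}^k e^{s_i}\dim W_i . \]
Choose $\theta$ attaining the minimum and put $L=\prod_i\GL(W_i)$. Let $H$ be the
closed subgroup of $L$ generated by the image of $G$ and the central element
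$(e^{s_1},\dots,e^{s_k})$. Let $\oH$ be the subgroup of $L$ which fixes every
$H$-invariant vector in every rational representation of $L$. Then
\[ \delta=\dim\oH . \]
The number $h$ of scalar matrices in $\oH$ is finite and is a period of $C(n)$.
\end{thm}

The last row of Figure~\ref{fig:seq} shows that $\delta$ can exceed $\dim G$.
For unipotent groups and for perfect groups the answer is the same as for
semisimple groups.

\begin{cor}\label{cor:nochar}
Let $G\subset\GL(V)$ be an algebraic group with finitely many characters, and let
$h$ be the number of scalar matrices in $G$. Then $a_V(n)=0$ unless $h$
divides $n$. There is a constant $C>0$ such that, for $n$ divisible by $h$,
\[ a_V(n)\sim C\,(\dim V)^n\,n^{-\frac12\dim G}. \]
\end{cor}

The generating function $\mathcal A(t)=\sum_n a_V(n)t^n$ is the Hilbert series
of the invariants of $G$ in a free associative algebra. The exponent $\delta$
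constrains its nature.

\begin{cor}\label{cor:nature}
Let $(G,V)$ be reduced. Then $\mathcal A(t)$ is rational if and only if $G$ is
finite. If $\delta$ is even and positive then $\mathcal A(t)$ is
transcendental.
\end{cor}

An algebraic growth rate and a rational exponent are what one expects of a
P-recursive integer sequence. In \S\ref{sec:nagata} we show that this is not
the reason behind Theorem~\ref{thm:main}.

\begin{thm}\label{thm:notP}
There is a connected solvable algebraic group of dimension~$8$ with a
representation $V$ such that the sequence $a_V(n)$ is not P-recursive.
\end{thm}

The proof gives two explicit pairs $(G,V)$ and shows that the difference of the
two sequences has a transcendental growth rate. So at least one of the two is
not P-recursive; we do not decide which. For words in linear groups, the failure
of P-recursiveness was proved by different methods by Garrabrant and Pak
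\cite{GP}.

The proof of Theorem~\ref{thm:main} uses ideas from several sources. We sum the
hook formula over a Gaussian window of partitions, as Berele and Regev do for
the codimensions of algebras with a polynomial identity \cite{BR}. The place of
finite generation is taken by the semigroup theorem of Kaveh and Khovanskii
\cite{KK}. Slope filtrations on tensor categories are treated by Andr\'e
\cite{Andre}, and were recently applied to a different asymptotic problem on
tensors by Alman, Li and Pratt \cite{ALP}.

\section{Invariant theory}\label{sec:inv}
In this section we construct the filtration and the group $\oH$ of
Theorem~\ref{thm:formula}. Groups are complex linear algebraic groups, not
necessarily connected. Modules are rational, and are finite-dimensional unless
the contrary is clear. The character group $X(G)$ is written additively. We use
$c$ and $C$ for positive constants which depend only on the fixed data and may
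change from line to line.

Since $V'^{\otimes n}\cap V''^{\otimes n}=(V'\cap V'')^{\otimes n}$, there is a
smallest subspace $V'\subset V$ such that
$(V^{\otimes n})^G\subset V'^{\otimes n}$ for all $n$. This is the \Dfn{support}
of the invariants, as in \cite{Koryukin}. It is a submodule.

\begin{defn}
The pair $(G,V)$ is \Dfn{reduced} if $V\neq0$, the group $G$ is a closed
subgroup of $\GL(V)$, and the support is $V$.
\end{defn}

It is enough to prove Theorem~\ref{thm:main} for reduced pairs.

\subsection{Slopes}
A \Dfn{degree} on $G$ is an element $\theta\in\Hom(X(G),\bR)$. For a module
$M\ne0$ put $\deg M=\theta(\det M)$ and $\mu(M)=\deg M/\dim M$. The determinant
of a submodule depends only on its composition factors, so the submodules of $M$
have finitely many determinants. Let $\mu_{\max}(M)$ be the largest slope
$\mu(M')$ of a non-zero submodule $M'$. The module $M$ is \Dfn{semistable} if
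$\mu_{\max}(M)=\mu(M)$. It is \Dfn{stable} if all its non-zero proper submodules
have smaller slope.

We use the following standard facts, see \cite{Andre}. Each module has a unique
filtration $0=M_0\subset\dots\subset M_k=M$ whose quotients are semistable with
strictly decreasing slopes. This is the \Dfn{Harder--Narasimhan filtration}. The
points $(\dim M_i,\deg M_i)$ are the vertices of the upper concave envelope of
the points $(\dim M',\deg M')$ for all submodules $M'$, and $M_i$ is the only
submodule at its vertex. The semistable modules of a given slope are the
iterated extensions of stable modules of that slope.

The next lemma is a tensor product theorem of the kind discussed in
\cite{Andre}. We include a short proof.

\begin{lemma}\label{lem:tensor}
The tensor product of two semistable modules is semistable.
\end{lemma}
\begin{proof}
We may assume that both modules are stable. Write $G=G_r\ltimes U$ with $G_r$
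reductive and $U$ unipotent. There is a real linear combination $\vartheta$ of
central cocharacters of $G_r$ such that $\deg M$ is the trace of $\vartheta$ on
$M$, for all $M$. Let $K$ be a maximal compact subgroup of $G_r$, and let
$(y_i)$ be an orthonormal basis of $\Lie U$ for a $K$-invariant Hermitian form.

A $G$-module $M$ gives a representation of a quiver, with the same lattice of
subobjects. The vertices are the simple $G_r$-modules $E$ occurring in $M$, and
the arrows from $E$ to $E'$ form an orthonormal basis of
$\Hom_{G_r}(\Lie U\otimes E,E')$. King's theorem \cite[\S6]{King} says that a
stable representation of a quiver has a metric solving the moment map equation.
In our notation, a stable module $M$ has a $K$-invariant Hermitian form such that
\begin{equation}\label{eq:king}
\vartheta+\sum_i[y_i,y_i^*]=\mu(M)\,\mathrm{id}_M .
\end{equation}
If two modules satisfy \eqref{eq:king} then so does their tensor product.
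Finally, \eqref{eq:king} implies semistability. Indeed, if $\pi$ is the
orthogonal projection onto a submodule $M'$, then the trace of $\pi[y_i,y_i^*]$
is $\|\pi y_i(1-\pi)\|^2\geqslant0$, and so $\deg M'\leqslant\mu(M)\dim M'$.
\end{proof}

It follows that the tensor product of Harder--Narasimhan filtrations, indexed by
slopes, is the Harder--Narasimhan filtration of the tensor product. In
particular
\begin{equation}\label{eq:mumax}
\mu_{\max}(M\otimes M')=\mu_{\max}(M)+\mu_{\max}(M').
\end{equation}

Let $0=V_0\subset\dots\subset V_k=V$ be the Harder--Narasimhan filtration of $V$.
Let $W_i=V_i/V_{i-1}$ have dimension $d_i$, determinant $\chi_i$ and slope
$s_i$. Choose a splitting $V=\bigoplus_iW_i$ as a vector space.

\begin{cor}\label{cor:nonneg}
The invariants in $V^{\otimes n}$ lie in the sum of the subspaces
$W_{i_1}\otimes\dots\otimes W_{i_n}$ with $s_{i_1}+\dots+s_{i_n}\geqslant0$.
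\end{cor}
\begin{proof}
Take the first step of the Harder--Narasimhan filtration of $V^{\otimes n}$ which
contains a given non-zero invariant. Its image in the corresponding quotient
spans a submodule of slope $0$. That quotient is semistable, so its slope is at
least $0$.
\end{proof}

\subsection{Optimal degrees}\label{sec:opt}
From now until the end of \S\ref{sec:asy} the pair $(G,V)$ is reduced and
$d=\dim V$. Let $\bs(\theta)=(\bs_1\geqslant\dots\geqslant\bs_d)$ be the list in
which $s_i$ is repeated $d_i$ times, and put
\[ Z(\theta)=\sum_{a=1}^d e^{\bs_a}=\sum_{i=1}^kd_ie^{s_i}. \]
By the description of the concave envelope, each partial sum
$\bs_1+\dots+\bs_a$ is the maximum of finitely many rational linear forms in
$\theta$. So $\bs$ is continuous, and there is a finite rational polyhedral fan
on each cone of which $\bs$ is a rational linear map.

\begin{lemma}
The function $Z$ attains its minimum.
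\end{lemma}
\begin{proof}
The image of $\bs$ is a finite union of polyhedral cones, so it is a closed
cone. If $s_1\leqslant0$ then, by Corollary~\ref{cor:nonneg}, the support is
contained in the sum of the $W_i$ with $s_i=0$. The support is $V$, so $\bs=0$.
By compactness, $\bs_1\geqslant c\|\bs\|$ on the image. Hence $\sum_ae^{\bs_a}$
is a proper function on the image.
\end{proof}

Fix a degree $\theta$ at which $Z$ is minimal, and put $\beta=Z(\theta)$. The
notation $W_i,d_i,\chi_i,s_i$ now refers to this degree. Let
$\fs\subset\bR^k$ be the smallest rational subspace containing
$s=(s_1,\dots,s_k)$. Let $S\subset(\bC^*)^k$ be the torus with Lie algebra
$\fs\otimes\bC$. It is the Zariski closure of the group generated by
$(e^{s_1},\dots,e^{s_k})$. We regard $X(S)$ as a lattice in $\fs^*$.

\begin{prop}\label{prop:opt}
The optimal degree has the following properties.
\begin{enumerate}
\item Every $\sigma\in\fs$ close to $s$ is the vector of slopes for some degree
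which gives the same filtration of $V$ as $\theta$.
\item $\sum_ie^{s_i}\chi_i=0$ in $X(G)\otimes\bR$, and
$\sum_id_ie^{s_i}\sigma_i=0$ for all $\sigma\in\fs$.
\item The number $\beta$ is algebraic.
\end{enumerate}
\end{prop}
\begin{proof}
First we show that the filtration for a degree $\theta'$ close to $\theta$
refines the filtration for $\theta$. By continuity of $\bs$ it has a step of
dimension $\dim V_i$. This step has maximal $\theta'$-degree among the
submodules of its dimension. There are finitely many determinants, so it also
has maximal $\theta$-degree. Hence it is $V_i$.

(1) Let $\Theta$ be the smallest rational subspace of $\Hom(X(G),\bR)$ containing
$\theta$. The cone of the fan which has $\theta$ in its relative interior contains
a neighbourhood of $\theta$ in $\Theta$. On this neighbourhood an equality
$\bs_a=\bs_b$ is a rational linear equation, so if it holds at $\theta$ then it
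holds identically. Hence the filtration is constant near $\theta$ in $\Theta$.
The slopes are given by the rational linear map
$\theta'\mapsto(\theta'(\chi_i)/d_i)_i$. The image of $\Theta$ is a rational
subspace containing $s$, so it contains $\fs$. This proves (1).

(2) Let $\eta$ be any degree. For $\theta+\varepsilon\eta$, the $d_i$ entries of
$\bs$ in the $i$-th block are $s_i+O(\varepsilon)$, and their sum is
$d_is_i+\varepsilon\eta(\chi_i)$. Therefore
\[ Z(\theta+\varepsilon\eta)=Z(\theta)+\varepsilon\sum_ie^{s_i}\eta(\chi_i)
+O(\varepsilon^2). \]
This gives the first equation. The second follows, since we have just seen that
each $\sigma\in\fs$ has the form $(\eta(\chi_i)/d_i)_i$.

(3) By (2), the point $(e^{s_1},\dots,e^{s_k})$ is a critical point of the
function $\sum_id_iz_i$ on $S$. The Hessian is the quadratic form
$\sum_id_ie^{s_i}\sigma_i^2$, which is positive definite on $\fs$. So the point
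is isolated in the complex critical locus. This locus is defined over $\bQ$, so
the $e^{s_i}$ are algebraic.
\end{proof}

Let $P\subset\GL(V)$ be the stabiliser of the filtration. Then $G\subset P$, and
$P=L\ltimes N$ where $L=\prod_i\GL(W_i)$ and $N$ is unipotent. The torus $S$ is
central in $L$. Let $G_L$ be the image of $G$ in $L$. The group $H$ of
Theorem~\ref{thm:formula} is $G_LS$.

\subsection{Observable hulls}
The group $\oH$ is known as the \Dfn{observable hull} of $H$ in $L$, see
\cite{Grosshans}. By the descending chain condition it is the stabiliser of a
single vector in an $L$-module. By a theorem of Bia{\l}ynicki-Birula, Hochschild
and Mostow \cite{BHM}, it follows that every $\oH$-module embeds in an $L$-module.
Consequently
\begin{equation}\label{eq:epi}
M^H=M^{\oH}\quad\text{for every $\oH$-module $M$.}
\end{equation}
A subgroup with this property is called \Dfn{epimorphic}.

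\begin{ex}\label{ex:B}
Let $B$ be the Borel subgroup of $\SL(2)$, and let $\chi$ be its character on the
stable line in $\bC^2$. Take $V=\bC^2\otimes(\chi\oplus\chi\oplus\chi^{-1})$ and
put $x=\theta(\chi)$. If $x>0$ then $Z>6$. If $x\leqslant0$ then $\bC^2$ is
semistable and $Z=4e^x+2e^{-x}$. So $\beta=4\sqrt2$. The torus $S$ has dimension
one, $H$ is the image of $B\times S$, and $\oH$ is the image of $\SL(2)\times S$.
So $\delta=4$.
\end{ex}

Modules induced from epimorphic subgroups are studied in \cite{BBK}. We need a
polynomial bound on their dimension. The proof compares a degree with orders of
vanishing, in the manner of the slope method \cite{Bost}.

\begin{lemma}\label{lem:ind}
There is a degree $\eta$ on $H$ such that, for every $t\geqslant0$ and every
$H$-module $E$ with $\mu_{\max}(E)\leqslant t$ for $\eta$,
\[ \dim\Ind_H^{\oH}E\leqslant C\,(1+t)^{\dim\oH}\dim E . \]
\end{lemma}
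\begin{proof}
By \eqref{eq:epi} the regular functions on $\oH/H$ are constant, so $\oH/H$ is
connected. Let $\fm=(\Lie\oH/\Lie H)^*\subset(\Lie\oH)^*$. If $\fm=0$ then
$H=\oH$, so we assume $\fm\neq0$.

We claim that some degree $\eta$ vanishes on the characters of $\oH$ and is
negative on $\det M$ for every non-zero $H$-submodule $M\subset\fm$. Suppose not.
There are finitely many such determinants. By linear programming duality there
are then non-zero submodules $M_1,\dots,M_r$ of $\fm$, with $r\geqslant1$ and
repetitions allowed, such that $\sum_i\det M_i$ is the restriction of a
character $\psi$ of $\oH$. The line
$\psi^{-1}\otimes\bigotimes_i\Lambda^{\dim M_i}M_i$ lies in an $\oH$-module and is
fixed pointwise by $H$. By \eqref{eq:epi} it is fixed by $\oH$, so $M_1$ is stable
under $\oH$. The annihilator of $M_1$ is then a proper $\oH$-stable ideal of
$\Lie\oH$ containing $\Lie H$. Hence the conjugates of the identity component of
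$H$ generate a closed normal subgroup $J$ with $\dim J<\dim\oH$. The image of $H$
in the affine group $\oH/J$ is finite, so there are non-constant $H$-invariant
functions on $\oH/J$. This is a contradiction, and the claim follows.

Write $\mu_{\max}(\fm)=-c<0$. Let $M$ be a finite-dimensional $\oH$-submodule of
$\Ind_H^{\oH}E$. Its elements are sections of a vector bundle on $\oH/H$. Filter
$M$ by the order of vanishing at the base point. The $i$-th quotient $\gr^iM$ is
an $H$-submodule of $E\otimes\Sym^i\fm\subset E\otimes\fm^{\otimes i}$. So
\eqref{eq:mumax} gives
\[ 0=\deg M\leqslant\sum_i(t-ic)\dim\gr^iM . \]
Thus the mean value of $i$ is at most $t/c$, and the quotients with
$i\leqslant 2t/c$ account for at least half of $\dim M$. Therefore
$\dim M\leqslant2\dim E\sum_{i\leqslant2t/c}\dim\Sym^i\fm$.
\end{proof}

\section{Asymptotics}\label{sec:asy}
In this section we prove Theorems~\ref{thm:main} and~\ref{thm:formula}. We put
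\[ \delta=\dim\oH,\qquad \Delta=\dim L-\delta-1,\qquad
\bp=\beta^{-1}(e^{\bs_1},\dots,e^{\bs_d}). \]
The vector $\bp=(p_1,\dots,p_d)$ is a probability vector. It is constant on each
of the $k$ blocks and decreases strictly from one block to the next.

\subsection{Highest weights}
Choose a basis of $V$ adapted to $\bigoplus_iW_i$, so that $P$ is block upper
triangular. For $\lambda\in\bZ^d$ put $|\lambda|=\sum_a\lambda_a$. Let $V_\lambda$
be the space of regular functions $f$ on $\GL(V)$ such that $f(bg)=\lambda(b)f(g)$
for all lower triangular $b$. Define $W_\lambda$ in the same way with $L$ in place
of $\GL(V)$. Under right translation these are the simple modules with highest
weight $\lambda$ if $\lambda$ is dominant, and are zero otherwise. The dimension
of a non-zero $W_\lambda$ is
\begin{equation}\label{eq:weyl}
D(\lambda)=\prod_{\substack{a<b\\ \text{in the same block}}}
\frac{\lambda_a-\lambda_b+b-a}{b-a}.
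\end{equation}

The torus $S$ acts on $W_\lambda$ by the restriction $\kappa(\lambda)\in X(S)$ of
$\lambda$. For $\kappa\in X(S)$ put $j(\kappa)=\langle\kappa,s\rangle$, and write
$j(\lambda)=j(\kappa(\lambda))=\sum_a\bs_a\lambda_a$.

Let $f^\lambda$ be the number of standard tableaux of shape $\lambda$. Put
$m(\lambda)=\dim V_\lambda^G$ if $\lambda$ is a partition, and $m(\lambda)=0$ for
all other $\lambda\in\bZ^d$. Schur--Weyl duality gives
\begin{equation}\label{eq:sw}
a_V(n)=\sum_{|\lambda|=n}f^\lambda\,m(\lambda).
\end{equation}

\begin{lemma}\label{lem:cone}
Let $\cK=\{\kappa(\lambda):m(\lambda)\neq0\}$. Then
$\|\kappa\|\leqslant C\,j(\kappa)$ for all $\kappa\in\cK$.
\end{lemma}
\begin{proof}
Let $m(\lambda)\ne0$, and let $\sigma$ lie in a small fixed ball about $s$ in
$\fs$. By Proposition~\ref{prop:opt}(1) and Corollary~\ref{cor:nonneg}, the module
$V_\lambda$ has a weight which is non-negative on $\sigma$. Since $\sigma$ is
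decreasing, the same holds for the highest weight. So
$\langle\kappa(\lambda),\sigma\rangle\geqslant0$ on the whole ball.
\end{proof}

For $|\lambda|=n$ put $x_\lambda=(\lambda-n\bp)/\sqrt n$.

\begin{lemma}\label{lem:hook}
For partitions $\lambda\in\bZ^d$ of $n$ we have
\[ f^\lambda=\beta^n\,e^{-j(\lambda)}\,n^{-(\dim L-1)/2}\,D(\lambda)\,
g_n(\lambda), \]
where $g_n(\lambda)\leqslant Ce^{-c\|x_\lambda\|^2}$. Moreover there is $c_0>0$
such that, uniformly for bounded $x_\lambda$,
\[ g_n(\lambda)=g(x_\lambda)+o(1),\qquad
g(x)=c_0\exp\Big(-\sum_a\frac{x_a^2}{2p_a}\Big). \]
\end{lemma}
\begin{proof}
The hook formula can be written as
\[ f^\lambda=\binom{n}{\lambda_1,\dots,\lambda_d}
\prod_{a<b}\frac{\lambda_a-\lambda_b+b-a}{\lambda_a+b-a}. \]
Since $\prod_ap_a^{\lambda_a}=\beta^{-n}e^{j(\lambda)}$, the multinomial
coefficient is $\beta^ne^{-j(\lambda)}$ times the probability of $\lambda$ in the
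multinomial distribution with parameter $\bp$. By Stirling's formula, for bounded
$x_\lambda$ this probability is asymptotic to a constant times
$n^{-(d-1)/2}g(x_\lambda)$. A factor with $a,b$ in different blocks is at most $1$
and tends to $1-p_b/p_a>0$. The other $(\dim L-d)/2$ factors give a constant times
$D(\lambda)/\prod(\lambda_a+b-a)$. This proves the second assertion.

If $\lambda_a\geqslant np_a/2$ for all $a$, then Stirling's formula and Pinsker's
inequality bound the probability by $Cn^{-(d-1)/2}e^{-\|x_\lambda\|^2/2}$, and the
upper bound follows. Otherwise $\|x_\lambda\|^2\geqslant cn$. The probability is
always at most $e^{-\|x_\lambda\|^2/2}$, and in this case the powers of $n$ are
absorbed by decreasing the constant in the exponent.
\end{proof}

\subsection{Covariants}
In this subsection we compare the invariants of $G$ with those of $\oH$. Put
\[ Q_\lambda=W_\lambda^{\oH}=W_\lambda^H,\qquad q(\lambda)=\dim Q_\lambda,\qquad
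Q=\bigoplus_{\lambda\in\bZ^d}Q_\lambda\subset\bC[L]. \]
Then $Q$ is a $\bZ^d$-graded domain. It need not be finitely generated. Let $Q^+$
be the subalgebra obtained by summing over partitions only. For an $\oH$-module
$E$, define the graded $Q$-module
\[ Q(E)=\bigoplus_{\lambda\in\bZ^d}(W_\lambda\otimes E)^{\oH}. \]

\begin{prop}\label{prop:module}
For each $\kappa\in\cK$ there are an $\oH$-module $E_\kappa$ and a graded
$Q^+$-submodule $R_\kappa\subset Q(E_\kappa)$ such that
\[ \dim E_\kappa\leqslant C(1+j(\kappa))^C,\qquad
\dim(R_\kappa)_\lambda=\begin{cases}m(\lambda)&\text{if }\kappa(\lambda)=\kappa,\\
0&\text{otherwise.}\end{cases} \]
For $\kappa=0$ we can take $E_0=\bC$ and $R_0=Q^+$.
\end{prop}
\begin{proof}
Let $\cE=\bC[L\backslash P]$. As an $L$-module it is $\Sym(\fn^*)$, where
$\fn=\Lie N$. The function $j$ is positive on the weights of $S$ in $\fn$. So the
sum $\cE_t$ of the weight spaces of $\cE$ with $j\geqslant-t$ is a
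finite-dimensional $P$-submodule. We have $\cE_0=\bC$, and $N$ acts trivially on
the quotients of the filtration $(\cE_t)$.

The two projections from $P$ to $L$ and to $L\backslash P$ identify $\bC[P]$ with
$\bC[L]\otimes\cE$. The lower triangular group times $P$ is dense in $\GL(V)$. So
restriction of functions gives $P$-equivariant embeddings
\[ V_\lambda\subset W_\lambda\otimes\cE \]
which respect products. Here $N$ acts trivially on $W_\lambda$. Taking
$N$-invariants shows that $V_\lambda$ contains $W_\lambda\otimes1$ when $\lambda$
is a partition. Together with Corollary~\ref{cor:nonneg}, this gives
\[ Q_\lambda\otimes1\subset V_\lambda^G\subset(W_\lambda\otimes\cE_{j(\lambda)})^G
\]
for all partitions $\lambda$. If $\kappa(\lambda)=0$ then the outer terms are
equal, and if $\kappa(\lambda)\ne0$ then $Q_\lambda=0$. This proves the last
assertion.

Fix $\kappa\in\cK$ and put $j=j(\kappa)$. By the first inclusion, the sum of the
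$V_\lambda^G$ over the partitions with $\kappa(\lambda)=\kappa$ is a $Q^+$-module.
Filter it using $(\cE_t)$, and let $R_\kappa$ be the associated graded module.
With $E=\gr\cE_j$ we obtain
\[ R_\kappa\subset\bigoplus_{\kappa(\lambda)=\kappa}(W_\lambda\otimes E)^{G_L}. \]
Let $G_L\times S$ act on $E$, with $G_L$ acting as before and $S$ acting by the
character $-\kappa$. Let $E'\subset E$ be the subspace fixed by the kernel of
$G_L\times S\to H$. Then $E'$ is an $H$-module, and the right hand side above is
$\bigoplus_{\lambda\in\bZ^d}(W_\lambda\otimes E')^H$. By Frobenius reciprocity this
is isomorphic, as a graded $Q$-module, to $Q(E_\kappa)$ with
$E_\kappa=\Ind_H^{\oH}E'$.

It remains to bound $\dim E_\kappa$. We have
$E\subset\bigoplus_{i\leqslant Cj}\Sym^i(\fn^*)$, so
$\dim E'\leqslant C(1+j)^C$. Extend the degree $\eta$ of Lemma~\ref{lem:ind} along
the injection $X(H)\to X(G_L\times S)$. By \eqref{eq:mumax} and
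Lemma~\ref{lem:cone}, every non-zero submodule of $E'$ has slope at most
$C(j+\|\kappa\|)\leqslant Cj$. Now apply Lemma~\ref{lem:ind}.
\end{proof}

\begin{lemma}\label{lem:filter}
For every $\oH$-module $E$, the module $Q(E)$ has a finite filtration by graded
$Q$-submodules such that each quotient embeds in $Q$, up to a shift of the
grading.
\end{lemma}
\begin{proof}
Since $E$ embeds in an $L$-module, we may assume that it is an $L$-module. An
element of $Q(E)_\lambda$ is a map $f\colon L\to E$ such that
$f(bgx)=\lambda(b)\,x^{-1}f(g)$ for lower triangular $b\in L$ and for $x\in\oH$.
Put $\tilde f(g)=gf(g)$. Then $\tilde f(bgx)=\lambda(b)\,b\tilde f(g)$. Choose a
complete flag $(E_i)$ in $E$ which is stable under the lower triangular group,
and let $\nu_i$ be the weight of $E_i/E_{i-1}$. Filter $Q(E)$ by the condition
that $\tilde f$ takes values in $E_i$. For such an $f$, the reduction of
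$\tilde f$ modulo $E_{i-1}$ is an element of $Q_{\lambda+\nu_i}$. This gives the
embeddings.
\end{proof}

\subsection{Lattice points}
In this subsection we count the invariants of $\oH$ with highest weight near
$n\bp$. Let $X_0\subset\bZ^d$ be the group of characters of $L$ which are trivial
on $H$, and hence on $\oH$. These are units of $Q$. The two equations in
Proposition~\ref{prop:opt}(2) say that $\bp$ restricts to zero in
$X(G_L)\otimes\bR$ and in $X(S)\otimes\bR$. Hence
\[ \bp\in X_0\otimes\bR . \]
So we can choose $\xi_n\in X_0$ such that $\xi_n-n\bp$ is bounded. Since
$|\bp|=1$, the sizes $|\xi|$ for $\xi\in X_0$ form a non-zero subgroup $h_0\bZ$.
We may arrange that $|\xi_n|=n$ whenever $h_0$ divides $n$. It also follows that
$\oH$ contains only finitely many scalar matrices.

Let $\Pi=\{\alpha\in\bZ^d:Q_\alpha\ne0\}$. By the definition of $\oH$, a scalar $z$
lies in $\oH$ if and only if $z^{|\alpha|}=1$ for all $\alpha\in\Pi$. So the number
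$h$ of scalar matrices in $\oH$ is the greatest common divisor of these $|\alpha|$.

\begin{lemma}\label{lem:box}
For an $\oH$-module $E$ and $T\geqslant1$ put
\[ B(E,n,T)=\sum_{|\lambda|=n,\ \|\lambda-n\bp\|\leqslant T}
\dim W_\lambda\cdot\dim Q(E)_\lambda . \]
Then $B(E,n,T)\leqslant C\,T^\Delta\dim E$, with $C$ independent of $E$, $n$ and
$T$. If $h_0$ divides $n$ and $T\geqslant C$, then
$B(\bC,n,T)\geqslant c\,T^\Delta$.
\end{lemma}
\begin{proof}
Use the decomposition $\bC[L]=\bigoplus_\lambda W_\lambda^*\otimes W_\lambda$. It
shows that $B(E,n,T)$ is the dimension of a space of maps $f\colon L\to E$ such
that $f(zgx)=z^nx^{-1}f(g)$ for $z\in\bC^*$ and $x\in\oH$. The group $\bC^*\oH$
has dimension $\delta+1$. Choose a closed subvariety $Y\subset L$ of dimension
$\Delta$ such that $Y\bC^*\oH$ is dense. Then $f$ is determined by its restriction
to $Y$. The coordinates of $f/\xi_n$ are polynomials of degree at most $CT$ in the
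entries of $g$ and $g^{-1}$. The restrictions of such polynomials to $Y$ span a
space of dimension at most $CT^\Delta$. This gives the upper bound.

Since $\oH$ is the stabiliser of a vector, the algebra $\bC[L]^{\oH}$ has
transcendence degree $\dim L/\oH=\Delta+1$. It is graded by $|\lambda|$ and has a
homogeneous unit of non-zero degree. So its part of degree zero contains $\Delta$
algebraically independent elements. The monomials of degree at most $cT$ in these
elements involve only highest weights of norm at most $T/2$. Multiplying them by
$\xi_n$ gives the lower bound.
\end{proof}

We now use the approximation theorem of Kaveh and Khovanskii \cite[\S1.1]{KK}, in
the following form. Let $\Sigma$ be any subsemigroup of a lattice. Let $\bZ\Sigma$
be the group and $\cC$ the closed convex cone which it generates. If $\Omega$ is
a compact subset of the relative interior of $\cC$, then
$\bZ\Sigma\cap t\Omega\subset\Sigma$ for all large $t$.

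\begin{lemma}\label{lem:equi}
There are a non-zero Radon measure $\omega$ on $\bR^d$ and a function
$\epsilon\colon\bZ^d\to\bR_{\geqslant0}$, with $\epsilon(0)=1$ and
$\epsilon(\nu+\alpha)=\epsilon(\nu)$ for $\alpha\in\Pi$, such that the following
holds. Let $\nu\in\bZ^d$, and let $\phi$ be continuous with compact support. Then
\begin{equation}\label{eq:equi}
\sum_{\lambda\in\bZ^d,\ |\lambda|=n}q(\lambda-\nu)\,|D(\lambda)|\,\phi(x_\lambda)
\end{equation}
is zero if $n\not\equiv|\nu|\pmod h$, and is
$n^{\Delta/2}\big(\epsilon(\nu)\int\phi\,d\omega+o(1)\big)$ otherwise.
\end{lemma}
\begin{proof}
The first case is clear, so let $n\equiv|\nu|\pmod h$. Restriction to the upper
unitriangular subgroup of $L$ embeds $W_\alpha$ in the space of polynomials of
degree at most $C\|\alpha\|$ in the matrix entries. Fix a monomial order. Let
$\Sigma$ be the set of pairs $(\alpha,u)$ such that $u$ is the leading exponent of
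a non-zero element of $Q_\alpha$. Then $\Sigma$ is a semigroup, it has exactly
$q(\alpha)$ points above $\alpha$, and $\|u\|\leqslant C\|\alpha\|$ on its cone
$\cC$.

The cone $\cC$ contains the line through $(\xi,0)$, for some $\xi\in X_0$ with
$|\xi|\neq0$. So $\cC$ is the direct sum of this line and the section $\cC_0$ on
which $|\alpha|=0$. Let $e_1=\dim\cC_0$.

Substitute $\lambda=\xi_n+\nu+\alpha$ in \eqref{eq:equi}. Then
$q(\lambda-\nu)=q(\alpha)$, $D(\lambda)=D(\alpha+\nu)$ and
$x_\lambda=\alpha/\sqrt n+o(1)$. The condition $|\lambda|=n$ becomes
$|\alpha|=r_n$, where $r_n$ is a bounded multiple of $h$. So we are summing over
the points of $\Sigma$ with $|\alpha|=r_n$. The points of $\bZ\Sigma$ with
$|\alpha|=r_n$ form a bounded translate of a fixed lattice of rank $e_1$. The
boundary of a convex set has measure zero. Hence, by the approximation theorem,
\[ n^{-e_1/2}\sum_{(\alpha,u)\in\Sigma,\ |\alpha|=r_n}\psi(\alpha/\sqrt n)
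\longrightarrow\int_{\cC_0}\psi(\alpha) \]
for every continuous $\psi$ with compact support. The integral is with respect to
Lebesgue measure normalised by that lattice.

Call a pair $(a,b)$ in \eqref{eq:weyl} frozen if $\alpha_a=\alpha_b$ for all
$\alpha\in\Pi$. Let $\epsilon(\nu)$ be the absolute value of the product of the
frozen factors of $D(\nu)$. Let $e_2$ be the number of other pairs, and let
$D_1(x)$ be the product of $|x_a-x_b|/(b-a)$ over these pairs. Then
$n^{-e_2/2}|D(\sqrt n\,x+\nu)|$ tends to $\epsilon(\nu)D_1(x)$, locally uniformly on
the span of $\Pi$. The function $D_1$ is not identically zero on $\cC$ and is
constant in the direction $\xi$, so it is not identically zero on $\cC_0$.

Define $\omega$ by $\int\phi\,d\omega=\int_{\cC_0}D_1\phi$. We have proved the lemma
with $e_1+e_2$ in place of $\Delta$. Now take $\nu=0$ and compare with both bounds
of Lemma~\ref{lem:box}, for $T$ a constant multiple of $\sqrt n$. This gives
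$e_1+e_2=\Delta$.
\end{proof}

\begin{prop}\label{prop:limit}
For each $\kappa\in\cK$ there is a sequence $c_\kappa(n)\geqslant0$ with period $h$
such that, for every continuous $\phi\geqslant0$ with compact support,
\[ n^{-\Delta/2}\sum_{|\lambda|=n,\ \kappa(\lambda)=\kappa}
m(\lambda)\,D(\lambda)\,\phi(x_\lambda)=c_\kappa(n)\int\phi\,d\omega+o(1). \]
Moreover $c_0(n)=1$ when $h$ divides $n$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:module} and Lemma~\ref{lem:filter}, the $Q^+$-module
$R_\kappa$ has a finite filtration whose quotients embed in shifts of $Q$. Let $J$
be a non-zero quotient, with $J_\lambda\subset Q_{\lambda-\nu}$ for all $\lambda$.
Choose a non-zero element $y\in J_{\nu+\alpha}$, where $\alpha\in\Pi$.

Let $n$ be large and let $x_\lambda$ lie in the support of $\phi$. If
$Q_{\lambda-\nu-\alpha}\ne0$ then $\lambda-\nu-\alpha$ is weakly decreasing on each
block. It is also $n\bp+O(\sqrt n)$, so it is a partition. Hence
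$y\,Q_{\lambda-\nu-\alpha}\subset J_\lambda$. Since $Q$ is a domain,
\[ q(\lambda-\nu-\alpha)\leqslant\dim J_\lambda\leqslant q(\lambda-\nu). \]
Multiply by $|D(\lambda)|\,\phi(x_\lambda)$ and sum. Lemma~\ref{lem:equi} gives the
same estimate for the two outer sums. So the proposition holds, with
$c_\kappa(n)$ the sum of $\epsilon(\nu)$ over the non-zero quotients such that
$|\nu|\equiv n\pmod h$. For $\kappa=0$ there is one quotient, $Q^+$, and $\nu=0$.
\end{proof}

\subsection{Asymptotic formulae}
We can now sum \eqref{eq:sw}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:formula}]
By \eqref{eq:sw} and Lemma~\ref{lem:hook},
\[ \frac{a_V(n)}{\beta^nn^{-\delta/2}}=\sum_{\kappa\in\cK}e^{-j(\kappa)}\,
n^{-\Delta/2}\sum_{|\lambda|=n,\ \kappa(\lambda)=\kappa}
m(\lambda)\,D(\lambda)\,g_n(\lambda). \]
Fix $\kappa$ and an integer $i\geqslant0$, and consider the terms with
$i\leqslant\|x_\lambda\|<i+1$. Apply Proposition~\ref{prop:module}, and then
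Lemma~\ref{lem:box} with $E=E_\kappa$ and $T=(i+1)\sqrt n$. The sum of these terms
is at most
\[ C\,e^{-j(\kappa)}(1+j(\kappa))^C\,(i+1)^\Delta e^{-ci^2}. \]
This bound does not depend on $n$. By Lemma~\ref{lem:cone} it is summable over
$\kappa$ and $i$. So, with an error which is arbitrarily small uniformly in $n$,
we may keep finitely many $\kappa$ and cut off $x_\lambda$ by a continuous function
with compact support. Lemma~\ref{lem:hook} and Proposition~\ref{prop:limit} then
give
\[ \frac{a_V(n)}{\beta^nn^{-\delta/2}}=C(n)+o(1),\qquad
C(n)=\Big(\int g\,d\omega\Big)\sum_{\kappa\in\cK}e^{-j(\kappa)}c_\kappa(n)<\infty .
\]
The sequence $C(n)$ has period $h$, and the term $\kappa=0$ shows that $C(0)>0$.

The tensor product of invariants is invariant, so
$a_V(r+n)\geqslant a_V(r)\,a_V(n)$. Letting $n\to\infty$ through multiples of $h$
gives $C(r)\geqslant a_V(r)\beta^{-r}C(0)$. So $C(r)=0$ implies $a_V(r)=0$.
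Finally, $\beta$ is algebraic by Proposition~\ref{prop:opt}(3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nochar}]
A tensor power of $\Lambda^dV$ is trivial, so the pair is reduced. The only degree
is $0$. Hence $\beta=\dim V$, $L=\GL(V)$ and $H=G$. By Chevalley's theorem $G$ is
the stabiliser of a line in an $L$-module. It acts on this line by a character
of finite order, so it is the stabiliser of a vector in a tensor power. Therefore
$\oH=G$. The scalar matrices in $G$ force $a_V(n)=0$ unless $h$ divides $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nature}]
If $G$ is finite then $\mathcal A(t)$ is the average of
$1/(1-t\operatorname{tr}g)$ over $g\in G$. Conversely, a rational $\mathcal A(t)$
has a pole at $1/\beta$ by Pringsheim's theorem. Then $a_V(n)$ is not
$o(\beta^n)$, so $\delta=0$. Hence $S$ is trivial, so $s=0$ and $k=1$. It follows
that $G$ is contained in the finite group $\oH$.

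If $\delta=2r>0$ then $(t\,\frac{d}{dt})^{r-1}\mathcal A(t)$ is asymptotic to a
positive multiple of $-\log(1-\beta t)$ as $t$ increases to $1/\beta$. This is
impossible for an algebraic function.
\end{proof}

\section{Nagata sequences}\label{sec:nagata}
In this section we prove Theorem~\ref{thm:notP}. The notation is independent of
the previous two sections. The groups, and the relation between their invariants
and linear systems, are due to Nagata \cite{Nagata}; see also Mukai \cite{Mukai}.
The use of an irrational cone of divisors to produce irregular dimension counts
goes back to Cutkosky and Srinivas \cite{CS}.

Let $z_1,\dots,z_{10}$ be distinct complex numbers and put $P_i=(1,z_i,z_i^3)$.
Let $G_z\subset\SL(2)^{10}$ be the group of tuples
\[ \left(\begin{pmatrix}t&c_i\\0&t^{-1}\end{pmatrix}\right)_{1\leqslant i\leqslant10}
\quad\text{with }t\in\bC^*\text{ and }\sum_ic_iP_i=0 . \]
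It is connected and solvable of dimension $8$. Let $Y_i$ be the vector
representation of the $i$-th factor, and put $(w_1,\dots,w_{10})=(2,2,1,\dots,1)$.

\begin{defn}
The \Dfn{Nagata sequence} $a_z(n)$ is the sequence $a_V(n)$ for the group $G_z$
and the representation $V=t^{-5}\otimes\bigotimes_iY_i^{\otimes w_i}$.
\end{defn}

We compare two choices. For the first, $z$, the linear relations over $\bQ$ between
the $z_i$ are spanned by
\[ z_1+\dots+z_{10}=0,\qquad z_1+z_2=z_3+z_4 . \]
For the second, $z'$, there are no such relations.

\subsection{Linear systems}
Let $X$ and $X'$ be the blow-ups of the plane at the ten points for $z$ and for
$z'$. Identify their Picard groups using the class $\ell$ of a line and the
exceptional classes $E_i$. The points lie on the cuspidal cubic $x_0^2x_2=x_1^3$.
Its strict transform $C=3\ell-\sum_iE_i$ is an integral anticanonical curve with
$C^2=-1$. If $D=e\ell-\sum_im_iE_i$ and $D\cdot C=0$, then $D$ has trivial
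restriction to $C$ if and only if $\sum_im_iz_i=0$.

Put $\epsilon=(1,1,-1,-1,0,\dots,0)$ and
\[ A=10\,\ell-3\sum_iE_i,\qquad B=\sum_i\epsilon_iE_i . \]
On $X$ the classes with trivial restriction to $C$ form the lattice
$\Lambda=\bZ A+\bZ B$. On $X'$ the only such class is $0$. We have
$(xA+yB)^2=10x^2-4y^2$. This is not $0$ unless $x=y=0$. Reducing $5x^2-2y^2$
modulo $5$ shows that it is never $-2$. Hence, on both surfaces,
\begin{equation}\label{eq:nocurve}
\text{no curve disjoint from $C$ has self-intersection $0$ or $-2$.}
\end{equation}

Linear systems on such surfaces are described in general by Harbourne
\cite{Harbourne}. We give a direct proof of what we need.

\begin{prop}\label{prop:jump}
The difference $h^0(X,D)-h^0(X',D)$ is $1$ if $D$ lies in
\[ \Omega=\{xA+yB+kC:\ x,y,k\in\bZ,\ k\geqslant0,\ 2|y|<\sqrt{10}\,x\}, \]
and is $0$ otherwise.
\end{prop}
\begin{proof}
Call an integral curve negative if its self-intersection is negative. By
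adjunction and \eqref{eq:nocurve}, a negative curve $E\ne C$ has $E^2=-1$ and
$E\cdot C=1$. By Riemann--Roch, $h^0(D)\geqslant\chi(D)=1+\frac12(D^2+D\cdot C)$
whenever $D\cdot\ell\geqslant0$.

The two surfaces have the same classes of negative curves. We prove this by
induction on the degree with respect to a class which is ample on both. Let
$E\neq C$ be a negative curve on one surface. By Riemann--Roch its class is
effective on the other. If the divisor there is not integral, it has a component
$\Gamma$ with $E\cdot\Gamma<0$, and this is a negative curve of smaller degree. By
induction $\Gamma$ is also the class of an integral curve on the first surface.
This contradicts $E\cdot\Gamma<0$.

If $D\cdot\Gamma<0$ for a negative curve $\Gamma$, then replacing $D$ by $D-\Gamma$
does not change $h^0$ on either surface. We check that it does not change
membership of $\Omega$ either. Let $F=xA+yB$ with $2|y|<\sqrt{10}\,x$. For a
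negative curve $E\ne C$ we have $(E+C)^2=0$. So $F\cdot E=F\cdot(E+C)>0$ by the
Hodge index theorem. Thus for $k\geqslant0$
\[ (F+kC)\cdot E\geqslant1,\qquad(F+kC)\cdot C=-k . \]
The condition $D\cdot\Gamma<0$ is equivalent to $(D-\Gamma)\cdot\Gamma\leqslant0$. So
if one of $D$ and $D-\Gamma$ lies in $\Omega$, then $\Gamma=C$ and both do.

Each replacement lowers the degree. We may therefore assume either that $D$ is
effective on neither surface, or that it is effective on one and meets every
negative curve non-negatively. In the first case $D\notin\Omega$, since the classes
in $\Omega$ are effective by Riemann--Roch. In the second case $D$ is nef on one
surface, so $D^2$, $D\cdot C$ and $D\cdot\ell$ are non-negative. Then $D$ is
effective, and hence nef, on both.

Suppose $D^2>0$. By Kawamata--Viehweg vanishing,
$h^0(D)=\chi(D-C)+h^0(C,D|_C)$. The last term is $D\cdot C$ if this is positive.
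If $D\cdot C=0$ it is $1$ when $D|_C$ is trivial and $0$ otherwise. So the
difference is $1$ if $D\in\Lambda$ and $0$ otherwise. For a nef class with $D^2>0$,
the conditions $D\in\Lambda$ and $D\in\Omega$ are equivalent.

Suppose $D^2=0$. Since $D$ is nef, $D\notin\Omega$. We show that $h^0(D)=\chi(D)$
on both surfaces. This is clear if $h^0(D)=1$. Otherwise the moving part of $|D|$
is nef and orthogonal to $D$, so it is proportional to $D$ by the Hodge index
theorem. It therefore defines a fibration over the projective line whose general
fibre $\Phi$ is integral and proportional to $D$. By \eqref{eq:nocurve} we have
$\Phi\cdot C>0$, and adjunction gives $\Phi\cdot C=2$. Hence $D=r\Phi$ with
$r=\chi(D)-1$, and $h^0(D)=r+1$.
\end{proof}

\subsection{Recurrence relations}
In this subsection we show that the difference $b(n)=a_z(n)-a_{z'}(n)$ satisfies
no linear recurrence with polynomial coefficients.

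The module $\bigotimes_i\Sym^{\lambda_i}Y_i$ is the space of polynomials in
$u_1,\dots,u_{10}$ of degree at most $\lambda_i$ in $u_i$. The unipotent radical of
$G_z$ acts by the translations $u_i\mapsto u_i+c_i$. So its homogeneous invariants
of degree $e$ are the polynomials $f(\sum_iu_iP_i)$, where $f$ is a ternary form of
degree $e$ with multiplicity at least $e-\lambda_i$ at $P_i$. They form a space of
dimension $h^0(D)$, where $D=e\ell-\sum_i(e-\lambda_i)E_i$. The torus acts on this
space by $t^{|\lambda|-2e}$. For $D=xA+yB+kC$ we have
\begin{equation}\label{eq:lambda}
\lambda_i=7x+2k+y\epsilon_i,\qquad |\lambda|-2e=50x+14k .
\end{equation}

The multiplicity of $\Sym^r\bC^2$ in $(\bC^2)^{\otimes N}$ is
\[ M(N,r)=\frac{2(r+1)}{N+r+2}\binom{N}{(N+r)/2} \]
if $0\leqslant r\leqslant N$ and $r\equiv N\pmod2$, and is zero otherwise. So
Proposition~\ref{prop:jump} gives
\begin{equation}\label{eq:b}
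b(n)=\sum_{\substack{xA+yB+kC\in\Omega\\ 50x+14k=5n}}\ \prod_{i=1}^{10}
M(w_in,\ 7x+2k+y\epsilon_i).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:notP}]
Put $\tau=\sqrt{10}/20$ and $\mathbf 1=(1,\dots,1)$. By \eqref{eq:lambda}, the
vectors $\lambda/n$ in \eqref{eq:b} lie in the triangle with vertices
\[ v^{\pm}=\tfrac7{10}\mathbf 1\pm\tau\epsilon,\qquad v^0=\tfrac57\mathbf 1 . \]
This triangle is contained in $(0,1)^{10}$. By Stirling's formula, a term of
\eqref{eq:b} with the right parities is $\exp(n\Psi(\lambda/n)+O(\log n))$, where
\[ \Psi(v)=-\sum_i\Big(\frac{w_i}2\log\frac{w_i^2-v_i^2}{4w_i^2}
+\frac{v_i}2\log\frac{w_i+v_i}{w_i-v_i}\Big). \]

The function $\Psi$ is concave. Its partial derivatives at $v^+$ are
$-\frac12\log\rho_i$, where $\rho_i=(w_i+v_i^+)/(w_i-v_i^+)>1$. We have
\[ \rho_1=\rho_2=\frac{27+10\tau}{13-10\tau}<3<
\frac{17-10\tau}{3+10\tau}=\rho_3=\rho_4 . \]
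So the derivative of $\Psi$ at $v^+$ is negative in the directions $-\epsilon$ and
$\mathbf 1$. The edges of the triangle at $v^+$ are $-2\tau\epsilon$ and
$\frac1{70}\mathbf 1-\tau\epsilon$. Hence the maximum of $\Psi$ on the triangle is
at $v^+$.

The sum \eqref{eq:b} has $O(n^2)$ terms, all non-negative. When $20$ divides $n$ we
can take $x=n/10$, $k=0$, and $y$ the largest even integer below $\tau n$. This term
has the right parities, and $\lambda/n$ tends to $v^+$. Therefore
\[ \gamma=\limsup_{n\to\infty}b(n)^{1/n}=e^{\Psi(v^+)} . \]
The formula for $\Psi$ shows that $\gamma$ is a non-zero algebraic number times
$(\rho_3/\rho_1)^\tau$. Here $\rho_3/\rho_1>1$ is algebraic, and $\tau$ is algebraic
and irrational. By the Gelfond--Schneider theorem, $\gamma$ is transcendental.

Suppose that both Nagata sequences are P-recursive. Then so is $b(n)$. Its terms
are integers, so its generating function satisfies a linear differential equation
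with coefficients in $\bQ[t]$. By Pringsheim's theorem $1/\gamma$ is a singular
point, and hence a root of the leading coefficient. This is a contradiction.
\end{proof}

\end{document}
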